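\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\begin{document}
\title{A Fixed Number of Eigenvalues Determines Every Triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse spectral problem for triangles asks how much of the Dirichlet spectrum is needed to recover a triangle. Chang and DeTurck proved in 1989 that finitely many eigenvalues suffice, their number depending on the triangle. We prove that there is an absolute constant $N$ such that any two triangles with the same first $N$ eigenvalues are congruent. The proof rests on exact characteristic equations for thin triangles, which remain smooth in suitable parameters when one or two angles tend to zero.
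\end{abstract}

\noindent{\footnotesize Mathematics Subject Classification (MSC2020): 35R30, 58J53, 35B25}

\section{Introduction}

A basic problem in spectral geometry is to recover the shape of a membrane from its frequencies of vibration. Since only finitely many frequencies can be measured, it is natural to ask whether a fixed number of them is enough when the shape depends on finitely many parameters. Triangles are the standard test case.

In this paper we prove that a fixed number of Dirichlet eigenvalues determines a triangle among all triangles. The difficulty is that the space of shapes is not compact. The low eigenfunctions of a thin triangle concentrate near its widest part. When the two smallest angles have different orders of magnitude, the first corrections to the eigenvalues can be reproduced by a circular sector of suitable size and opening, and the shape appears only at higher order. Moreover, uniqueness requires comparing triangles that are arbitrarily close to each other, which an expansion with a small remainder cannot do. We therefore derive exact equations for the eigenvalues and show that they are smooth up to the degenerate shapes. We then solve the two limiting inverse problems, together with their linearizations.

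That the whole spectrum determines a triangle was proved by Durso \cite{Du} with the wave trace, and by Grieser and Maronna \cite{GM} with the heat trace. The closest result to ours is due to Chang and DeTurck \cite{CD}. They showed that the first $N$ eigenvalues suffice, with $N$ depending on the first two. Their argument gives no bound on $N$ as the triangle degenerates. On numerical grounds, Antunes and Freitas \cite{AF} conjectured that the first three eigenvalues always suffice; see also \cite{GM,LS}. G\'omez-Serrano and Orriols \cite{GO} proved that the first, second and fourth do not. To our knowledge, it was not known whether any fixed number of eigenvalues works for all triangles. Asymptotic expansions for thin triangles and related domains were obtained in \cite{Fr,FS,DR,OB}.

We use several standard devices. Eigenvalue problems are often reduced to a short arc, where a singular part of finite rank is separated from a regular part; see \cite{AKKL} for small boundary windows. Replacing the end of a long domain by a correction to its length appears in \cite{GJ}. Lemma \ref{lem:Z} is a form of Olver's expansion of the zeros of Bessel functions \cite{Ol}. For nondegenerate triangles we use analyticity, as in \cite{CD} and, for hyperbolic surfaces, \cite{BC}.

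The plan of the paper is the following. Section 2 states the result and collects the facts we need on thin sectors. Section 3 treats triangles with a single small angle. Section 4 treats triangles with two small angles, either comparable or well separated. Section 5 deals with nondegenerate triangles and completes the proof. We close with some remarks.

\section{Formulation of the problem}

\subsection{Statement of the result}

Let $T\subset\R^2$ be a triangle with angles $\alpha\le\beta\le\gamma$. Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $-\Delta$ in $T$ with the Dirichlet condition, repeated according to multiplicity. Our goal is the following theorem.

\begin{theorem}\label{main}
There is an integer $N$ such that any two triangles $T$ and $T'$ with $\lambda_n(T)=\lambda_n(T')$ for $n=1,\dots,N$ are congruent.
\end{theorem}

Call a sequence of pairs $(T_j,T_j')$ \emph{ambiguous} if, for each $j$, the two triangles are not congruent and have the same first $j$ eigenvalues. Subsequences of an ambiguous sequence are ambiguous. We have to show that no such sequence exists.

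Every sequence of triangles has a subsequence along which the angles converge and which is of one of the following types:
\begin{itemize}
\item[(O)] $\alpha$ has a positive limit;
\item[(A)] $\alpha\to0$ and $\beta$ has a positive limit;
\item[(B)] $\beta\to0$ and $\alpha/\beta$ has a positive limit;
\item[(C)] $\beta\to0$ and $\alpha/\beta\to0$.
\end{itemize}
We shall work with the quantities
\begin{equation}
x_n=\ln\frac{\lambda_n}{\pi^2},\qquad g=x_2-x_1,\qquad r_n=\frac{x_n-x_1}{x_2-x_1}.
\end{equation}
A dilation adds the same constant to every $x_n$. Hence $g$ and $r_n$ depend only on the angles.

Throughout, \emph{smooth} means $\mathcal C^\infty$ up to the boundary of the parameter range. Such functions extend smoothly across the boundary, so the inverse and implicit function theorems apply there. We also use Whitney's theorem \cite{Wh}: a smooth function that is even in a variable $\kappa$ is a smooth function of $\kappa^2$ and the remaining variables. The notation $O(\ep^\infty)$ means $O(\ep^k)$ for every $k$.

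\subsection{Solutions in a thin sector}

Consider a circular sector of angle $\alpha$ whose arc has length $w$. Write its polar coordinates as $((w/\alpha)e^{-\alpha s},\alpha y)$, with $s>0$ and $0<y<1$. This change of variables is conformal. The arc is $\{s=0\}$, and the equation $\Delta u+\lambda u=0$ becomes
\begin{equation}\label{sector}
u_{ss}+u_{yy}+\mu e^{-2\alpha s}u=0,\qquad \mu=\lambda w^2 .
\end{equation}
Put $\vp_k(y)=\sqrt2\sin k\pi y$ and $\vp=\vp_1$. A solution with finite Dirichlet integral that vanishes for $y=0,1$ splits as $u=v(s)\vp(y)+u^\perp$, where $u^\perp$ is orthogonal to $\vp$ for each $s$. We call $v$ the first mode. It solves
\begin{equation}\label{mode}
v''+(\mu e^{-2\alpha s}-\pi^2)v=0 .
\end{equation}
For $\mu>0$ define $\ep$, $h$ and $E$ by
\begin{equation}\label{scales}
\ep=(2\pi^2\alpha)^{1/3},\qquad h=\frac{\ep^2}{\pi^2},\qquad \mu=\pi^2e^{hE},
\end{equation}
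so that $h\ep=2\alpha$. Then $v$ is a multiple of $A_h(\ep s-E)$, where $A_h$ is the solution of
\[
A_h''=q_hA_h,\qquad q_h(t)=\frac{1-e^{-ht}}{h},\qquad q_0(t)=t,
\]
that decays as $t\to+\infty$ and satisfies $A_h(1)=\Ai(1)$. In particular, $A_0$ is the Airy function $\Ai$.

For $\mu\le2\pi^2$, the operator $-\Delta-\mu e^{-2\alpha s}$ is bounded below by $2\pi^2$ on functions orthogonal to $\vp$. Hence $u^\perp$ is determined by its trace $f=\sum_{k\ge2}f_k\vp_k$ on the arc. Traces lie in the space $H^{1/2}_{00}$, with squared norm $\sum kf_k^2$. We set
\[
\mathcal D(\mu,\alpha)[f]=\int_0^\infty\!\!\int_0^1\big(|\nabla u^\perp|^2-\mu e^{-2\alpha s}|u^\perp|^2\big)\,dy\,ds\ \ge0 .
\]
This also makes sense for $\alpha=0$, where $\mathcal D(\mu,0)[f]=\sum_{k\ge2}\sqrt{k^2\pi^2-\mu}\,f_k^2$.

\begin{lemma}\label{lem:smooth}
The function $A_h(t)$ is smooth for $t\in\R$ and $0\le h\le1$. The form $\mathcal D(\mu,\alpha)$ is smooth for $\mu\le2\pi^2$ and $\alpha\ge0$, in the norm of bounded quadratic forms on $H^{1/2}_{00}$.
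\end{lemma}

\begin{proof}
Let $P$ be either $-\p_s^2+q_h(s)$ on $(1,\infty)$, or $-\Delta-\mu e^{-2\alpha s}$ on functions in the half-strip that are orthogonal to $\vp$. We impose Dirichlet conditions. In both cases $P\ge1/2$, and the solution in question is $u_0-P^{-1}(Pu_0)$, where $u_0$ is a fixed extension of the boundary data with bounded support.

Conjugation by $e^{cs}$ lowers the real part of the form of $P$ by $c^2$. Therefore, for $0\le c\le1/2$, the inverse $P^{-1}$ is bounded from $e^{-cs}H^{-1}$ to $e^{-cs}H^1_0$, locally uniformly in the parameters. The derivatives of order $k$ of the potential with respect to the parameters are $O((1+s)^{k+1})$. So multiplication by the potential is a smooth family of maps from $e^{-cs}L^2$ to $e^{-c's}L^2$ whenever $c'<c$.

The resolvent identity, applied repeatedly with intermediate exponents, now shows that $P^{-1}$ is a smooth family of maps from $e^{-s/2}H^{-1}$ to $H^1_0$. The claim on $A_h$ follows from this and the differential equation. The claim on $\mathcal D$ follows because $\mathcal D[f]$ is the bilinear form of $P$ evaluated on $u^\perp$ and $u_0$.
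\end{proof}

Since $q_h>0$ on $(0,\infty)$, the zeros of $A_h$ are negative. They are simple. We write them as $-a_n(h)$, with $0<a_1(h)<a_2(h)<\cdots$, and put $a_n=a_n(0)$. Each $a_n(h)$ is smooth in $h$. The next lemma describes all of them by one function.

\begin{lemma}\label{lem:Z}
There is a smooth function $Z(X,\alpha)$, defined near $(0,0)$, such that for every $n$
\begin{equation}\label{olver}
Z\big(ha_n(h),\alpha\big)=h\big(a_n+\vartheta_n(\ep)\big),
\end{equation}
where $\vartheta_n$ and its derivative are $O(\ep^\infty)$. The function $Z_0=Z(\cdot,0)$ is analytic, $Z_0(0)=0$, $Z_0'(0)=1$, and
\begin{equation}\label{ZZ}
\frac{Z_0(X)}{Z_0'(X)}=3\Big(1-\frac{\artanh\sqrt{1-e^X}}{\sqrt{1-e^X}}\Big)\qquad\text{for small }X<0 .
\end{equation}
\end{lemma}

\begin{proof}
In the variable $X=-ht$, the equation for $A_h$ is $h^3A_{XX}+(e^X-1)A=0$, and $h^3=4\alpha^2/\pi^2$. The function $\tilde A=Z_X^{-1/2}\Ai(-Z/h)$ solves the same equation with $e^X-1$ replaced by
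\[
ZZ_X^2+\tfrac12h^3\{Z;X\},
\]
where the braces denote the Schwarzian derivative. We make this expression equal to $e^X-1$ for a formal series $Z=\sum Z_k(X)\alpha^{2k}$.

The leading term is given by $\frac23Z_0^{3/2}=\int_0^X\sqrt{e^s-1}\,ds$. It is analytic at $0$ and has the stated properties. For $k\ge1$ we get $Z_0'^2Z_k+2Z_0Z_0'Z_k'=R_k$, where $R_k$ is analytic and determined by the earlier terms. This equation has the solution
\[
Z_k=Z_0^{-1/2}\int_0^X\frac{R_k}{2Z_0'Z_0^{1/2}},
\]
which is analytic at $0$. By Borel's lemma there is a smooth $Z$ with this Taylor series in $\alpha$.

Let $X_n$ solve $Z(X_n,\alpha)=ha_n$, and put $t_n=-X_n/h$, so that $t_n\to-a_n$. Cut $\tilde A$ off near a fixed negative value of $X$, where it is exponentially small. As a function of $t$, it then solves the equation of $A_h$ up to an error $O(\ep^\infty)$ in $L^2(t_n,\infty)$. Hence the Wronskian of $A_h$ and $\tilde A$ at $t_n$ is $O(\ep^\infty)$. Since $\tilde A(t_n)=0$ and $\tilde A'(t_n)\to\Ai'(-a_n)\ne0$, we get $A_h(t_n)=O(\ep^\infty)$. Thus $t_n=-a_n(h)+O(\ep^\infty)$, which gives $\vartheta_n=O(\ep^\infty)$. Finally, $h\vartheta_n$ is a smooth function of $\ep$ by \eqref{olver}, so the same bound holds for $\vartheta_n'$.
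\end{proof}

\subsection{Deviation from a sector}

For a thin Dirichlet sector, the quantities $g$ and $r_3$ take the values
\[
g^*(h)=h\big(a_2(h)-a_1(h)\big),\qquad r^*(h)=\frac{a_3(h)-a_1(h)}{a_2(h)-a_1(h)} .
\]
The function $S=r^*\circ(g^*)^{-1}$ is smooth near $0$. For a triangle with small $g$ we define
\begin{equation}
d=S(g)-r_3 .
\end{equation}
This number is determined by the first three eigenvalues.

In two of our cases we shall find that $x_n=hE_n$, where
\begin{equation}\label{model}
E_n+\rho\,l(\rho^2E_n)=a_n(h),\qquad h=\frac{\sigma^2\rho^2}{\pi^2}.
\end{equation}
Here $\rho\ge0$ is small, and both $E_n$ and the function $l(z)$ depend smoothly on parameters that include $\sigma$ and $\rho$. Write $l(z)=l_0+l_1z+l_2(z)z^2$. Then
\[
(1+\rho^3l_1)E_n+\rho l_0=a_n(h)-\rho^5E_n^2\,l_2(\rho^2E_n).
\]
The affine change on the left does not affect $r_3$. Hence $r_3=r^*(h)-\rho^5K_1$, where $K_1$ is smooth and
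\[
K_1=C_*l_2(0)\quad\text{at }\rho=0,\qquad C_*=\frac{(a_3-a_1)(a_3-a_2)}{a_2-a_1}>0 .
\]
Also, $g-g^*(h)$ is $h\rho^3$ times a smooth function. So $S(g)-r^*(h)$ is $\sigma^2\rho^5$ times a smooth function. We have proved the following lemma.

\begin{lemma}\label{lem:d}
If \eqref{model} holds for $n=1,2,3$, then $d=\rho^5K$ with $K$ smooth. At $\sigma=\rho=0$ we have $K=\frac12C_*\,l''(0)$.
\end{lemma}

\section{Triangles with a single small angle}

\subsection{The effective length}

Let $\kappa=\tan\frac{\gamma-\beta}{2}$. Along a sequence of type (A), $\kappa$ has a finite limit. We let $\kappa$ take both signs, since a change of sign is a reflection. We fix a number $L$ larger than all the values of $|\kappa|$ under consideration.

Normalize the size of $T$ so that the bisector of the angle $\alpha$ has length $1/\alpha+L$. Remove the sector of radius $1/\alpha$ centered at that vertex. Its arc has length $w=1$. The remaining part $Q$ is a curvilinear quadrilateral whose sides depend smoothly on $(\alpha,\kappa)$, up to $\alpha=0$. For $\alpha=0$ it is the trapezoid
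\[
\{-L+\kappa(y-\tfrac12)<s<0,\quad 0<y<1\}.
\]
We identify $Q$ with a fixed rectangle by diffeomorphisms that depend smoothly on $(\alpha,\kappa)$ and preserve the coordinate $y$ on the arc. For $\alpha=0$ we use the map $(s,y)\mapsto(s-s\kappa(y-\frac12)/L,\,y)$ on $(-L,0)\times(0,1)$, which is analytic in $\kappa$.

On the functions in $H^1(Q)$ that vanish on $\p Q\cap\p T$, consider the form
\[
\mathcal B[u]=\int_Q\big(|\nabla u|^2-\lambda u^2\big)+\mathcal D(\lambda,\alpha)[f],
\]
where $f$ is the part of the trace on the arc that is orthogonal to $\vp$. For $\alpha=0$ and $\lambda\le\pi^2$ we have $\mathcal B[u]\ge\int_Qu_s^2$. Since $u$ vanishes on the oblique side, $\mathcal B$ is coercive. It stays coercive for nearby parameters. By Lemma \ref{lem:smooth},
\[
M(\lambda,\alpha,\kappa)=\min\Big\{\mathcal B[u]:\ \int_0^1u(0,y)\vp(y)\,dy=1\Big\}
\]
is a smooth positive function.

Suppose that $u$ is an eigenfunction of $T$, with first mode $v$ in the sector. The weak form of the equation is
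\[
\mathcal B(u,\chi)=v'(0)\int_0^1\chi(0,y)\vp(y)\,dy
\]
for all test functions $\chi$ on $Q$. So $u$ is determined by $v$, and $v'(0)=Mv(0)$. Conversely, a nonzero decaying solution of \eqref{mode} with $v'(0)=Mv(0)$ produces an eigenfunction. In particular, the eigenvalues near $\pi^2$ are simple.

Put $x=\ln(\lambda/\pi^2)$, and continue to $s<0$ the solution of \eqref{mode} with $v(0)=1$ and $v'(0)=M$. For $x=\alpha=0$ it is $1+Ms$, which has a simple zero. For small $x$ and $\alpha$ this zero persists at a point $s=-\ell(x,\alpha,\kappa)$. The function $\ell$ is smooth and even in $\kappa$. The solution decays as $s\to+\infty$ exactly when $A_h(-\ep\ell-x/h)=0$.

The triangle lies in a strip of width $1+O(\alpha)$, so $x_1\ge-C\alpha$. Also, $x+2\alpha\ell$ is increasing in $x$ for small $\alpha$. It follows that, for each $n$ and all small $\alpha$,
\begin{equation}\label{needle}
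x_n+2\alpha\,\ell(x_n,\alpha,\kappa)=ha_n(h).
\end{equation}
After division by $h$ this is \eqref{model}, with $\sigma=1$, $\rho=\ep$ and $l(z)=\ell(z/\pi^2,\alpha,\kappa)$. By the implicit function theorem, $E_n=x_n/h$ is smooth in $(\ep,\kappa)$. With Lemma \ref{lem:d} we obtain the following result.

\begin{prop}\label{propA}
Along a sequence of type {\rm(A)}, we have $x_n/h\to a_n$ for the normalized triangles. In particular $g\to0$ and $r_n\to(a_n-a_1)/(a_2-a_1)$. Moreover, $d/g^{5/2}$ is bounded.
\end{prop}

\subsection{The limiting half-strip}

We now take $\alpha=0$ and study how $\ell$ depends on $\kappa$. Put $\tau_k=\sqrt{k^2\pi^2-\lambda}$ and $\tau=\tau_1$.

By coercivity, $M(\lambda,0,\kappa)$ is analytic in $(\lambda,\kappa)$ for all $\lambda\le\pi^2$. For $\lambda<\pi^2$, extend the minimizer by zero to $(-2L,0)\times(0,1)$ and keep only its first mode. This gives $M\ge\tau\coth(2L\tau)>\tau$. Hence
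\[
m(\lambda,\kappa):=\ell-L=\frac1\tau\artanh\frac{\tau}{M}-L
\]
extends analytically to all $\lambda\le\pi^2$, including negative values. Clearly $m(\lambda,0)=0$.

For $\kappa,\kappa'\ge0$ define
\begin{equation}\label{G}
G(\lambda)=\frac{m(\lambda,\kappa')-m(\lambda,\kappa)}{\kappa'^2-\kappa^2},
\end{equation}
to be read as the derivative with respect to $\kappa^2$ when $\kappa=\kappa'$. We show that $G$ is never constant.

Let $\lambda\le0$ and $Y=y-\frac12$. Shift $s$ by $L$, so that the domain becomes the half-strip $\Pi=\{s>\kappa Y,\ 0<y<1\}$. A multiple of the minimizer extends to a solution $u$ of $\Delta u+\lambda u=0$ in $\Pi$ that vanishes on $\p\Pi$. Its higher modes decay at infinity, and its first mode is
\[
v(s)=\frac{\sinh\tau(s+m)}{\tau}\qquad\text{for }s\ge|\kappa|/2 .
\]
The maximum principle gives
\begin{equation}\label{maxp}
0\le u\le\frac{e^{\tau(s+m)}}{2\tau}\,\vp(y).
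\end{equation}
Extend $u$ by zero to the full strip. Then $\Delta u+\lambda u$ is a nonnegative measure $\psi(y)\,dy$ carried by the oblique side.

Since $\Pi$ is convex, $u$ is $H^2$ up to the corners \cite{Gr}, and Hadamard's variational formula applies. If the oblique side moves in the $s$ direction with an affine velocity $\chi(y)$, the formula gives $v(L)^2\dot M=\int_0^1\chi\,(\p_\nu u)^2dy$. Since $M=\tau\coth\tau(L+m)$, this means that $\dot m=-\int_0^1\chi\,(\p_\nu u)^2dy$. For the translation $\chi=1$ we know that $\dot m=-1$. Taking $\chi=1$ and then $\chi=Y$, we get
\begin{equation}\label{had}
\int_0^1(\p_\nu u)^2dy=1,\qquad \p_\kappa m=-\int_0^1Y(\p_\nu u)^2dy>-\frac12 .
\end{equation}

We claim that, for $\kappa>0$,
\begin{equation}\label{limits}
m\to-\frac\kappa2\quad\text{and}\quad\p_\kappa m\to-\frac12\qquad\text{as }\lambda\to-\infty .
\end{equation}
Let $v(s)=\int_0^1u\vp\,dy$ for all $s$, and put $b(s)=e^{\tau(s+m)}/(2\tau)-v(s)$. Since $\psi\ge0$, we have $b''\le\tau^2b$. Thus $e^{-\tau s}(b'+\tau b)$ is nonincreasing. It vanishes for $s>\kappa/2$, where $b=e^{-\tau(s+m)}/(2\tau)$. So it is nonnegative, and $e^{\tau s}b$ is nondecreasing.

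Fix $s_0\in(0,\kappa/2)$. On the section $s=s_0$, the function $u$ vanishes for $\kappa Y>s_0$. By \eqref{maxp}, $b(s_0)\ge c_0e^{\tau(s_0+m)}/(2\tau)$, with $c_0>0$ independent of $\lambda$. The monotonicity of $e^{\tau s}b$ then yields $e^{-2\tau m}\ge c_0e^{2\tau s_0}$, so $\limsup m\le-s_0$. On the other hand, \eqref{had} gives $m\ge-\kappa/2$. This proves the first limit.

By that limit and \eqref{maxp}, $u$ is exponentially small in $\tau$ on $\{s\le s_0\}$, for every $s_0<\kappa/2$. The local $H^2$ estimate loses only a power of $\tau$. Hence the probability measure $(\p_\nu u)^2dy$ concentrates at $y=1$, and the second limit follows from \eqref{had}.

If $\kappa+\kappa'>0$, then \eqref{had} and \eqref{limits} show that $G(\lambda)>-1/(2\kappa+2\kappa')$ for $\lambda\le0$, and that $G$ tends to this bound as $\lambda\to-\infty$. So $G$ is not constant.

It remains to treat $\kappa=\kappa'=0$. Applying Green's formula to $u$ and the solutions $e^{-\tau_ks}\vp_k$ and $\vp\sinh\tau s$, we obtain
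\[
\int_0^1\psi\,e^{-\tau_k\kappa Y}\vp_k\,dy=0\quad(k\ge2),\qquad
\sinh\tau m=-\int_0^1\psi\,\vp\sinh(\tau\kappa Y)\,dy .
\]
The density $\psi$ is the conormal derivative of the solution transported to the fixed rectangle. So it is analytic in $\kappa$ with values in the dual of $H^{1/2}_{00}$, and $\psi=\vp+\kappa\psi_1+O(\kappa^2)$. Put $b_k=\int_0^1Y\vp\vp_k\,dy$, and note that $b_1=0$ and $b_2\ne0$. The first identity gives $\langle\psi_1,\vp_k\rangle=\tau_kb_k$ for $k\ge2$. The second gives $m=-\kappa^2\langle\psi_1,Y\vp\rangle+O(\kappa^3)$. Therefore
\[
G(\lambda)=-\sum_{k\ge2}b_k^2\sqrt{k^2\pi^2-\lambda},
\]
which is not constant either.

Finally, consider a linear relation between $1$, $Z_0(x)/Z_0'(x)$ and $G(\pi^2e^x)$ near $x=0$. By analyticity it holds for all $x<0$, with $Z_0/Z_0'$ continued by \eqref{ZZ}. As $x\to-\infty$, the function \eqref{ZZ} is unbounded, while $G(\pi^2e^x)\to G(0)$. So the coefficient of $Z_0/Z_0'$ is zero. Since $G$ is analytic and not constant, the other two coefficients are zero as well. Thus we have the following lemma.

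\begin{lemma}\label{indep}
For any $\kappa,\kappa'\ge0$, the analytic functions $1$, $Z_0(x)/Z_0'(x)$ and $G(\pi^2e^x)$ are linearly independent near $x=0$.
\end{lemma}

\subsection{Comparison of two triangles}

Suppose that $(T_j,T_j')$ is ambiguous and that both sequences are of type (A). We drop the index $j$ and mark the quantities of $T'$ with a prime. We take $\kappa,\kappa'\ge0$ and use the same $L$ for both triangles.

Normalize each triangle as in Section 3.1. Then there is a number $t$ such that $x_n'=x_n+t$ for $n\le j$. Put $b=h/h'-1$. By Proposition \ref{propA} and the equality $g=g'$, both $t$ and $b$ tend to zero. Since the original triangles are not congruent,
\[
\omega:=|b|+|t|+\alpha\,|\kappa'^2-\kappa^2|>0 .
\]

On a fixed neighborhood of $x=0$, define
\[
\Phi(x,\alpha,\kappa)=Z\big(x+2\alpha\ell(x,\alpha,\kappa),\alpha\big),\qquad
\Theta(x)=(1+b)\,\Phi(x+t,\alpha',\kappa')-\Phi(x,\alpha,\kappa).
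\]
We have $\ep'-\ep=O(\ep|b|)$. So \eqref{olver} and \eqref{needle} give, for every fixed $n$,
\begin{equation}\label{nodes}
\Theta(x_n)=h\big(\vartheta_n(\ep')-\vartheta_n(\ep)\big)=\omega\,O(\ep^\infty).
\end{equation}

Next we change the arguments of $\Phi$ one at a time. We use that $\Phi(x,0,\kappa)=Z_0(x)$, that $\ell$ is smooth in $\kappa^2$, and that $\alpha'-\alpha=O(\alpha|b|)=o(\omega)$. This yields
\[
\Theta=bZ_0+tZ_0'+2\alpha(\kappa'^2-\kappa^2)\,Z_0'\,G(\pi^2e^x)+o(\omega)
\]
in every $\mathcal C^k$ norm, where $G$ is formed with the limits of $\kappa$ and $\kappa'$. Along a subsequence, $\Theta/\omega$ therefore converges with all its derivatives to
\[
\Theta_\infty=b_\infty Z_0+t_\infty Z_0'+2c_\infty Z_0'\,G(\pi^2e^x),\qquad |b_\infty|+|t_\infty|+|c_\infty|=1 .
\]

Fix $k\ge0$. The points $x_1,\dots,x_{k+1}$ tend to $0$, and their mutual distances are of order $\ep^2$. By \eqref{nodes}, the divided difference of $\Theta/\omega$ at these points tends to zero. It also tends to $\Theta_\infty^{(k)}(0)/k!$. Hence the analytic function $\Theta_\infty$ vanishes identically, contrary to Lemma \ref{indep}. This proves the following theorem.

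\begin{theorem}\label{thmA}
There is no ambiguous sequence in which both $(T_j)$ and $(T_j')$ are of type {\rm(A)}.
\end{theorem}

\section{Triangles with two small angles}

\subsection{The characteristic equation}

Now let both $\alpha$ and $\beta$ be small, and put
\[
\sigma=(2\pi^2\beta)^{1/3},\qquad \rho=\frac{\ep}{\sigma}=\Big(\frac\alpha\beta\Big)^{1/3}.
\]
We allow $0\le\rho\le2$, so in this subsection $\alpha$ may exceed $\beta$.

Normalize $T$ so that the side joining the vertex of angle $\alpha$ to the obtuse vertex has length $1/\alpha+1$. The altitude from the obtuse vertex then has length $H=(1/\alpha+1)\sin\alpha$. Remove the sector of radius $1/\alpha$ at the vertex of angle $\alpha$, and the sector of radius $H/\sin\beta-1$ at the vertex of angle $\beta$. Their arcs have lengths $1$ and $w=\beta(H/\sin\beta-1)$. The function $w$ is smooth in $(\alpha,\beta)$ and equals $1$ at the origin.

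The altitude divides the remaining region $Q$ into two curvilinear quadrilaterals. They depend smoothly on $(\alpha,\beta)$ and are unit squares at the origin. We thus identify $Q$ with a $2\times1$ rectangle by bi-Lipschitz maps that are smooth in $(\alpha,\beta)$.

Define $\mathcal B$ as in Section 3.1, now with the terms $\mathcal D(\lambda,\alpha)$ and $\mathcal D(\lambda w^2,\beta)$ on the two arcs. Near $(x,\alpha,\beta)=0$, this form is coercive on the functions whose first modes vanish on both arcs. Minimizing it with prescribed values of these two modes gives a symmetric $2\times2$ matrix $\mathbf M(x,\alpha,\beta)$. This matrix is smooth, and
\[
\mathbf M(0,0,0)=\frac12\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
Let $v$ and $\tilde v$ be decaying first modes in the sectors of angles $\alpha$ and $\beta$. As before, they come from a solution in $T$ if and only if $(v'(0),\tilde v'(0))^T=\mathbf M\,(v(0),\tilde v(0))^T$, and they determine that solution. The condition can be written as
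\begin{equation}\label{transfer}
v(0)=\frac{\tilde v'(0)-M_{22}\tilde v(0)}{M_{12}},\qquad
v'(0)=\frac{M_{11}\tilde v'(0)-(\det\mathbf M)\,\tilde v(0)}{M_{12}} .
\end{equation}
In particular, the eigenvalues near $\pi^2$ are simple.

Write $x=hE=\sigma^2z/\pi^2$, so that $z=\rho^2E$. Up to a constant factor,
\[
\tilde v(s)=A_{\sigma^2/\pi^2}(\sigma s-\tilde z),\qquad \tilde z=z+2\pi^2\sigma^{-2}\ln w .
\]
We have $\beta=\sigma^3/(2\pi^2)$ and $\alpha=\rho^3\beta$. Hence $\tilde z-z$ is $\sigma$ times a smooth function of $(\sigma,\rho)$. Likewise, $\det\mathbf M$ is $\sigma^2$ times a smooth function of $(z,\sigma,\rho)$. So \eqref{transfer} takes the form
\begin{equation}\label{cauchy}
v(0)=U_0(z,\sigma,\rho),\qquad v'(0)=\sigma U_1(z,\sigma,\rho).
\end{equation}
Here $U_0$ and $U_1$ are smooth for bounded $z$ and small $\sigma\ge0$. At $\sigma=0$ they equal $\Ai(-z)$ and $-\Ai'(-z)$, respectively.

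Since $v$ must be a multiple of $A_h(\ep s-E)$, the eigenvalues are given by
\begin{equation}\label{char}
A_h(-E)\,U_1(\rho^2E,\sigma,\rho)-\rho A_h'(-E)\,U_0(\rho^2E,\sigma,\rho)=0 .
\end{equation}
The left side is smooth in $(E,\sigma,\rho)$. At $\sigma=0$ the equation is
\begin{equation}\label{char0}
\Ai(-E)\Ai'(-\rho^2E)+\rho\Ai'(-E)\Ai(-\rho^2E)=0 .
\end{equation}
For $\rho=0$ its roots are the numbers $a_n$. For $\rho>0$, the left side is a multiple of the Wronskian of the two decaying solutions of $-u''+Vu=Eu$, where $V(t)=\max(t,-\rho^{-3}t)$. In both cases all the roots are real, positive and simple.

Since $\lambda_1\ge\pi^2/H^2$, every eigenvalue of $T$ satisfies $E\ge-C\ep$. So the $n$th eigenvalue corresponds to the $n$th root, and the implicit function theorem gives the following result.

\begin{prop}\label{propflat}
For each $n$ we have $x_n=hE_n(\sigma,\rho)$, where $E_n$ is smooth for small $\sigma\ge0$ and $0\le\rho\le2$. The number $E_n(0,\rho)$ is the $n$th root of \eqref{char0}.
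\end{prop}

\subsection{Two comparable angles}

For $\rho>0$ we use the symmetric parameters
\[
\eta=\sigma\sqrt\rho=\sqrt{\sigma\ep},\qquad p=\rho^3+\rho^{-3}=\frac\alpha\beta+\frac\beta\alpha .
\]
They determine the angles. By Proposition \ref{propflat}, $\sqrt g/\eta$ and $r_n$ are smooth functions of $(\eta,\ln\rho)$, and the first is positive. Near $\rho=1$ they are even in $\ln\rho$, because exchanging $\alpha$ and $\beta$ does not change the shape. Hence they are smooth functions of $(\eta,p)$ near each point $(0,p)$ with $p\ge2$. We now study $r_n(0,p)$.

Let $a=1+\rho^3$ and $b=1+\rho^{-3}$. Then $1/a+1/b=1$ and $a+b=ab=p+2$. Consider the entire function
\[
W(\zeta,p)=-a^{1/3}\Ai'(a^{-2/3}\zeta)\Ai(b^{-2/3}\zeta)-b^{1/3}\Ai(a^{-2/3}\zeta)\Ai'(b^{-2/3}\zeta).
\]
It is symmetric in $a$ and $b$, so it is holomorphic in $p$ in a complex neighborhood of $[2,\infty)$. Its order in $\zeta$ is at most $3/2$, locally uniformly in $p$. Its zeros are simple and lie at the points $-e_n(p)$, where $e_n(p)=a^{2/3}E_n(0,\rho)$.

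With $\xi=\frac23t^{3/2}$, the classical expansions are
\[
\Ai(t)=\frac{e^{-\xi}}{2\sqrt\pi\,t^{1/4}}\Big(1-\frac{5}{72\xi}+O(\xi^{-2})\Big),\qquad
\Ai'(t)=-\frac{t^{1/4}e^{-\xi}}{2\sqrt\pi}\Big(1+\frac{7}{72\xi}+O(\xi^{-2})\Big).
\]
They give, for $|\arg\zeta|\le4\pi/5$ and $|\zeta|\to\infty$,
\begin{equation}\label{lnW}
\ln W(\zeta,p)=-\frac23\zeta^{3/2}+\ln\frac{(p+2)^{1/6}}{2\pi}+\frac{p+2}{48}\,\zeta^{-3/2}+O(|\zeta|^{-3}).
\end{equation}
This is locally uniform for complex $p$. By Cauchy's estimates it can be differentiated in $p$ and $\zeta$ for $|\arg\zeta|\le3\pi/4$.

Suppose first that $r_n(0,p)=r_n(0,p')$ for all $n$. Then $e_n(p')=A+Be_n(p)$ for some constants $A$ and $B>0$. By Hadamard's factorization theorem,
\[
W(B\zeta-A,p')=e^{c_0+c_1\zeta}\,W(\zeta,p).
\]
We let $\zeta\to+\infty$ and compare, in turn, the terms $\zeta^{3/2}$, $\zeta^{1/2}$ and $\zeta^{-3/2}$ in \eqref{lnW}. This gives $B=1$, $A=0$ and $p=p'$.

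Similarly, the $e_n(p)$ cannot be an affine image of the $a_n$. Indeed, the expansion of $\ln\Ai(\zeta)$ contains the term $-\frac14\ln\zeta$, whereas \eqref{lnW} contains no $\ln\zeta$.

Suppose next that $\p_pr_n(0,p)=0$ for all $n$, at some $p\ge2$. Then $\p_pe_n=A+Be_n$ for some real constants $A$ and $B$. Differentiating $W(-e_n(p),p)=0$ shows that
\[
\Psi(\zeta)=\frac{\p_pW-(A-B\zeta)\,\p_\zeta W}{W}
\]
is entire. As a quotient of entire functions of order at most $3/2$, it has order at most $3/2$. For $|\arg\zeta|\le3\pi/4$, formula \eqref{lnW} gives
\[
\Psi(\zeta)=(A-B\zeta)\big(\zeta^{1/2}+O(|\zeta|^{-5/2})\big)+\frac1{6(p+2)}+\frac{\zeta^{-3/2}}{48}+O(|\zeta|^{-3}).
\]
The remaining sector has opening $\pi/2<2\pi/3$. By the Phragm\'en--Lindel\"of principle, $\Psi$ has polynomial growth there too, so $\Psi$ is a polynomial. This forces $B=0$ and then $A=0$. The term $\zeta^{-3/2}/48$ now gives a contradiction.

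Hence, for each $p\ge2$, there is an $n$ with $\p_pr_n(0,p)\ne0$. At $(0,p)$ we also have $\p_\eta\sqrt g>0$ and $\p_p\sqrt g=0$. So the map $(\eta,p)\mapsto(\sqrt g,r_n)$ has an invertible differential at $(0,p)$, and it is injective near that point.

If both members of an ambiguous sequence were of type (B), the limits of all their $r_n$ would agree. Their parameters would then converge to the same point $(0,p)$. By local injectivity, $T_j$ and $T_j'$ would be similar for large $j$, and the equality of $\lambda_1$ would make them congruent. We have obtained the following theorem.

\begin{theorem}\label{thmB}
Along a sequence of type {\rm(B)}, $g\to0$, and for some $n$ the limit of $r_n$ differs from $(a_n-a_1)/(a_2-a_1)$. There is no ambiguous sequence in which both $(T_j)$ and $(T_j')$ are of type {\rm(B)}.
\end{theorem}

\subsection{Two well-separated angles}

We finally let both $\sigma$ and $\rho$ be small. As in Section 3.1, we continue to $s<0$ the solution of \eqref{mode} with the data \eqref{cauchy}. In the variable $\theta=\sigma s$ it satisfies
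\[
v_{\theta\theta}=q_{\sigma^2/\pi^2}(\rho^3\theta-z)\,v,\qquad v|_{\theta=0}=U_0,\qquad v_\theta|_{\theta=0}=U_1 .
\]
This problem is smooth in $(z,\sigma,\rho)$. At the origin its solution is affine, with a simple zero at $\theta=-c$, where
\[
c=-\frac{\Ai(0)}{\Ai'(0)}=\frac{0.35502\ldots}{0.25881\ldots}>1.37 .
\]
For small parameters the zero persists at $\theta=-l(z,\sigma,\rho)$, with $l$ smooth. The solution decays exactly when $A_h(-\rho l-E)=0$. Since $E_n(0,0)=a_n$, it follows that $E_n(\sigma,\rho)$ satisfies \eqref{model}.

At $\sigma=\rho=0$ the equation is $v_{\theta\theta}+zv=0$. Therefore
\[
l(z,0,0)=\frac{\arctan\big(\sqrt z\,f(z)\big)}{\sqrt z},\qquad f(z)=-\frac{\Ai(-z)}{\Ai'(-z)} .
\]
From $f'=1+zf^2$ we get $f=c+z+\frac12c^2z^2+O(z^3)$. Hence
\[
l(z,0,0)=f-\frac{zf^3}3+\frac{z^2f^5}5+O(z^3)
=c+\Big(1-\frac{c^3}3\Big)z+c^2\Big(\frac{c^3}5-\frac12\Big)z^2+O(z^3).
\]
Since $c^3>2.57$, the coefficient of $z^2$ is positive.

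By Lemma \ref{lem:d}, $d^{1/5}$ is $\rho$ times a smooth positive function near the origin. By Proposition \ref{propflat}, $\sqrt g$ is $\sigma\rho$ times a smooth positive function. So the map
\[
(\sigma,\rho)\mapsto\Big(\frac{\sqrt g}{d^{1/5}},\ d^{1/5}\Big)
\]
extends smoothly to the origin and vanishes there. Its differential at the origin is diagonal and invertible. Thus $g$ and $d$ determine the angles, and $\lambda_1$ then determines the size. This gives the following theorem.

\begin{theorem}\label{thmC}
There is $\delta>0$ such that, among the triangles with $\beta<\delta$ and $\alpha/\beta<\delta$, the first three eigenvalues determine the triangle up to congruence. Along a sequence of type {\rm(C)}, we have $g\to0$, $r_n\to(a_n-a_1)/(a_2-a_1)$ and $d/g^{5/2}\to+\infty$.
\end{theorem}

\section{Arbitrary triangles}

\subsection{Nondegenerate triangles}

The result of this subsection is essentially that of \cite{CD}. We give the argument in the form we need. It uses the theorem of \cite{Du,GM} that two triangles with the same Dirichlet spectrum are congruent.

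Suppose that $(T_j,T_j')$ is ambiguous and that both sequences are of type (O). Dilate each pair so that $\lambda_1=1$. Parametrize triangles by their three side lengths. Then the pairs converge to a pair $(T,T')$ of nondegenerate triangles. These have the same spectrum, so they are congruent.

An affine map onto a fixed triangle turns the Laplacians into an analytic family of operators with a common form domain. Let $\lambda$ be an eigenvalue of $T$, and let $I$ be the set of its indices. By analytic perturbation theory \cite[Chapter VII]{Ka}, the functions
\[
F_{\lambda,k}(R,R')=\sum_{n\in I}\big(\lambda_n(R)^k-\lambda_n(R')^k\big),\qquad1\le k\le|I|,
\]
are analytic near $(T,T')$. The ring of analytic germs is Noetherian, so finitely many of these functions generate the same ideal as all of them. Let $\mathcal V$ be the common zero set of these generators near $(T,T')$.

For large $j$, the pair $(T_j,T_j')$ lies in $\mathcal V$. The congruent pairs form a finite union of linear subspaces. By the curve selection lemma for semianalytic sets \cite{Lo}, there is an analytic arc $(R(t),R'(t))$, $|t|<t_0$, which passes through $(T,T')$ at $t=0$ and consists of noncongruent pairs in $\mathcal V$ for $t>0$. Each $F_{\lambda,k}$ vanishes on this arc for small $t>0$, although the range of $t$ may depend on $\lambda$.

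By the Rellich--Kato theorem \cite[Theorem VII.3.9 and Remark VII.4.22]{Ka}, the eigenvalues of $R(t)$ and of $R'(t)$ can be arranged in branches that are analytic on the whole interval. For each $\lambda$, the two finite families of branches through $\lambda$ have the same power sums for small $t>0$. So, after reordering, they coincide on the whole interval. Thus $R(t)$ and $R'(t)$ have the same spectrum for all $t$, and hence are congruent. This contradiction proves the following proposition.

\begin{prop}\label{propO}
There is no ambiguous sequence in which both $(T_j)$ and $(T_j')$ are of type {\rm(O)}.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

If the theorem were false, there would be an ambiguous sequence $(T_j,T_j')$. After passing to a subsequence, each of $(T_j)$ and $(T_j')$ has one of the four types. By Proposition \ref{propA} and Theorems \ref{thmB} and \ref{thmC}, the type can be read off from the eigenvalues:
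\begin{itemize}
\item $g$ has a positive limit in type (O), and tends to zero in the other types;
\item among the other types, (B) is the only one in which some $r_n$ does not tend to $(a_n-a_1)/(a_2-a_1)$;
\item $d/g^{5/2}$ is bounded in type (A) and tends to infinity in type (C).
\end{itemize}
Each of these quantities takes the same value on $T_j$ and $T_j'$ for large $j$. So the two sequences have the same type. This contradicts Proposition \ref{propO} or one of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}. \qed

\section{Conclusion}

We have shown that the number of Dirichlet eigenvalues needed to determine a triangle is bounded by an absolute constant $N$. Equivalently, the ratios $\lambda_2/\lambda_1,\dots,\lambda_N/\lambda_1$ determine the angles. The proof uses compactness and the Noetherian property, and it gives no numerical value for $N$. The conjecture of \cite{AF} that $N=3$ is not settled here, although Theorem \ref{thmC} confirms it within the class of triangles with $\alpha\ll\beta\ll1$. Equations \eqref{needle} and \eqref{char} may be useful for studying it for the other thin triangles.

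\end{document}
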